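# The Cahn–Hilliard equation converges to the Stefan problem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We let the gradient coefficient in the Cahn–Hilliard equation tend to zero while the double-well potential stays fixed. The formal limit is an ill-posed forward-backward equation. We prove that, for well-prepared data, solutions converge for all times to the solution of the two-phase Stefan problem. This limit was derived formally by Pego in 1989 and proved in one space dimension by Bellettini, Bertini, Mariani and Novaga. Our proof covers every dimension, the quartic and logarithmic potentials, and variable mobility. It needs no regularity of the free boundary. For arbitrary data of bounded energy, we show that the energy carried by microstructure and metastable states never increases, and that it controls the distance to the Stefan solution. We also show that the slope inequality behind the one-dimensional proof can fail in every higher dimension.

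## 1. Introduction

Let $W$ be a double-well potential. We study the limit $\varepsilon\to0$ in

$$
\partial_tu_\varepsilon=\operatorname{div}\big(m(u_\varepsilon)\nabla\mu_\varepsilon\big),\qquad 
\mu_\varepsilon=-\varepsilon^2\Delta u_\varepsilon+W'(u_\varepsilon),\qquad 
\partial_nu_\varepsilon=\partial_n\mu_\varepsilon=0\ \text{ on }\partial\Omega. \tag{1}
$$

For $\varepsilon=0$ this is a forward-backward parabolic equation. The question is which dynamics the regularization selects.

### Previous results

Colli, Fukao and Scarpa [10] obtain a forward-backward dynamic boundary condition by letting the surface gradient coefficient vanish in a Cahn–Hilliard system. Their limit is well posed because the bulk gradient energy remains and gives compactness. Vanishing-diffusion limits in the bulk are also known when a viscosity is retained [11], or when the concave part of $W$ is scaled to zero [9]. Here we treat the case in which none of these mechanisms is present, so that $u_\varepsilon$ may oscillate on the scale $\varepsilon$.

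Pego [16] found by formal asymptotics that (1) follows a Stefan problem for times of order $1$, and the Mullins–Sekerka flow for times of order $1/\varepsilon$. The second regime, in which the energy is $O(\varepsilon)$, was treated rigorously in [1, 8]. For measure-valued descriptions of the first regime, see [18].

The best convergence result for the first regime is that of Bellettini, Bertini, Mariani and Novaga [4]. They prove convergence to the Stefan problem on the **one-dimensional** torus, for $m=1$ and well-prepared data. Delgadino [12] treats $m(u)=u$, also in one dimension. See [15] for a recent survey. Both proofs use the Sandier–Serfaty scheme [17]. In [4] the key step is the slope inequality

$$
\liminf_{\varepsilon\to0}\|\nabla\mu_\varepsilon\|_{L^2}\ \ge\ \|\nabla F'(u)\|_{L^2} \tag{2}
$$

for time-independent $u_\varepsilon\rightharpoonup u$ of bounded energy, where $F$ is the convex envelope of $W$. Its proof uses the first integral of an ordinary differential equation. To my knowledge, convergence was open in every dimension $d\ge2$, even for the quartic potential.

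### Setting

Let $\Omega\subset\mathbb R^d$, $d\ge1$, be a bounded smooth domain. The proofs apply equally to a flat torus. Put $V=H^1(\Omega)$ and $Q=\Omega\times(0,T)$, with $T>0$ arbitrary. Unlabelled norms are $L^2(\Omega)$ norms. For $v$ of mean zero, put $\|v\|_*=\|\nabla\mathcal Nv\|$, where $\mathcal N$ inverts $-\Delta$ with Neumann conditions.

Let $I\supset[-1,1]$ be an open interval and $W\in C^1(I)$. We assume, with constants $K,\kappa>0$:

- **(W1)** $W\ge0$, $W(\pm1)=0$, and $W'(s)+Ks$ is nondecreasing.
- **(W2)** $W'(s)-\kappa s$ is nondecreasing on each component of $I\setminus(-1,1)$.
- **(W3)** Either $I$ is bounded and $|W'|\to\infty$ at both ends, or $I=\mathbb R$ and $C^{-1}|s|^p-C\le|W'(s)|\le C(1+|s|^p)$ for some $p\ge1$.
- **(M)** $m\in C(I)$ and $0<m_0\le m\le m_1$.

After normalization, this includes the quartic and the logarithmic (Flory–Huggins) potentials. We extend $W$ to $\overline I$ by its limits, and by $+\infty$ elsewhere. Its convex envelope $F$ equals $0$ on $[-1,1]$ and $W$ outside. Write

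$$
e_\varepsilon=\tfrac{\varepsilon^2}2|\nabla u_\varepsilon|^2+W(u_\varepsilon),\qquad E_\varepsilon(t)=\int_\Omega e_\varepsilon(t).
$$

A *weak solution* of (1) is a pair

$$
u_\varepsilon\in H^1(0,T;V^*)\cap L^\infty(0,T;V)\cap L^2(0,T;H^2(\Omega)),\qquad \mu_\varepsilon\in L^2(0,T;V),
$$

with $u_\varepsilon\in I$ a.e. and $\partial_nu_\varepsilon=0$, which satisfies the first equation in $V^*$ and the second a.e. For existence see [3, 6, 13, 14]. We do not use uniqueness.

Throughout, $(u_\varepsilon,\mu_\varepsilon)$ is any family of weak solutions such that

$$
\sup_\varepsilon E_\varepsilon(0)<\infty,\qquad u_\varepsilon(0)\rightharpoonup u_0\ \text{ in }L^2(\Omega),\qquad \frac1{|\Omega|}\int_\Omega u_0\in I. \tag{3}
$$

Let $\bar u$ be the weak solution of the two-phase Stefan problem

$$
\partial_t\bar u=\operatorname{div}\big(m(\bar u)\nabla F'(\bar u)\big),\qquad \bar u(0)=u_0,
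$$

with no flux through $\partial\Omega$. Thus $\bar u\in H^1(0,T;V^*)\cap L^\infty(0,T;L^2)$ and $F'(\bar u)\in L^2(0,T;V)$. The equation has the form $\partial_t\bar u=\Delta A(\bar u)$ with $A$ nondecreasing (see Section 2). Existence and uniqueness follow from the classical theory of gradient flows in $H^{-1}$ [6].

### Results

**Theorem 1.** *Suppose that the data are well prepared, that is, $E_\varepsilon(0)\to\int_\Omega F(u_0)$. Then, as $\varepsilon\to0$,*

$$
u_\varepsilon\to\bar u\ \text{ in }C([0,T];V^*),\qquad \mu_\varepsilon\to F'(\bar u)\ \text{ strongly in }L^2(0,T;V),
$$

*and $E_\varepsilon(t)\to\int_\Omega F(\bar u(t))$ for every $t\in[0,T]$.*

The preparation hypothesis is the one used in [4]. It allows sharp interfaces and mushy regions.

Theorem 1 follows from a result for arbitrary data. We show in Section 2 that every sequence $\varepsilon\to0$ has a subsequence along which

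$$
u_\varepsilon\to u\ \text{ in }C([0,T];V^*),\qquad j_\varepsilon:=m(u_\varepsilon)\nabla\mu_\varepsilon\rightharpoonup j\ \text{ in }L^2(Q),\qquad e_\varepsilon(t)\overset{*}{\rightharpoonup}e(t). \tag{4}
$$

The last convergence holds for every $t$, in the sense of measures on $\overline\Omega$. By convexity, the density $e^a(t)$ of the absolutely continuous part of $e(t)$ satisfies $e^a(t)\ge F(u(t))$. Define the *stable region* and the energy outside it by

$$
P(t)=\{x:\ |u(x,t)|>1,\ e^a(x,t)=F(u(x,t))\},\qquad Y(t)=e(t)(\overline\Omega)-\int_{P(t)}F(u(t)).
$$

Let $P\subset Q$ be the set with sections $P(t)$, and put $g=F'(u)\mathbf 1_P$.

**Theorem 2.** *Assume only (3) and (4).*

1. *We have $g\in L^2(0,T;V)$. On $P$, we have $u_\varepsilon\to u$ and $\mu_\varepsilon\to g$ in measure, and $j=m(u)\nabla g$.*
2. *For $s=0$ and for a.e. $s>0$, and for a.e. $t>s$,*
$$
Y(t)+\frac1{m_1}\int_s^t\!\!\int_{\Omega\setminus P(r)}|j|^2\,dx\,dr\le Y(s). \tag{5}
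$$
3. *For all $t\in[0,T]$, we have $\|u(t)-\bar u(t)\|_*^2\le 8m_1t\,Y(0)$.*

For example, if $u_\varepsilon(0)=u_0\in V$ does not depend on $\varepsilon$, then

$$
\limsup_{\varepsilon\to0}\|u_\varepsilon(t)-\bar u(t)\|_*^2\le 8m_1t\int_{\{|u_0|<1\}}W(u_0).
$$

The next result shows that (2) cannot yield Theorem 1 in this generality.

**Proposition 3.** *For every $d\ge2$ there are a potential satisfying (W1)–(W3) and stationary solutions $u_\varepsilon\rightharpoonup u$ of (1), with bounded energy, such that $\nabla\mu_\varepsilon=0$ and $F'(u)\notin H^1(\Omega)$.*

The potential in this example is $C^1$ but not $C^2$.

We do not identify the limit for ill-prepared data, and we do not treat dynamic boundary conditions. Our potentials have one coexistence interval, whereas [4] allows several when $d=1$.

### Method

The proof has two parts. At a fixed time, the stable phase can border other states only where the chemical potential vanishes. This gives $g\in H^1$, although $F'(u)$ need not belong to $H^1$.

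In time, a local energy estimate shows that the points which leave the stable region abruptly, within time $\tau$, form a set of space-time measure $o(\tau)$. This gives a one-sided chain rule for the discontinuous functional $\int_{P(t)}F(u)$, and (5) follows.

## 2. Preliminaries

For $\lambda\ne0$, let $b(\lambda)\in I\setminus[-1,1]$ be the solution of $F'(b(\lambda))=\lambda$. Define

$$
b_+(\lambda)=\begin{cases}b(\lambda),&\lambda>0,\\ 1,&\lambda\le0,\end{cases}
\qquad
b_-(\lambda)=\begin{cases}-1,&\lambda\ge0,\\ b(\lambda),&\lambda<0.\end{cases}
$$

Both functions are $\kappa^{-1}$-Lipschitz. With $\mathcal A(\lambda)=\int_0^\lambda m(b(\sigma))\,d\sigma$, the Stefan problem reads $\partial_t\bar u=\Delta\mathcal A(F'(\bar u))$.

By (W1), $W'(s)\le K(1-s)$ for $s\le1$. For $k\neq0$, let $\ell_k(s)=F(b(k))+k(s-b(k))$ be the tangent to $F$ with slope $k$. Then

$$
W(s)-\ell_k(s)\ge F(s)-\ell_k(s)\ge c_\delta|s-b(k)|^2\qquad\text{if }|k|\ge\delta>0. \tag{6}
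$$

To check this, take $k\ge\delta$. For $s\ge1$, use (W2). For $s<1$, the middle term is at least $\frac\kappa2(b(k)-1)^2+\delta(1-s)+\frac\kappa2(-1-s)_+^2$.

**Lemma 4.** *Let $u\in H^2(\Omega)$ and $\mu\in V$ satisfy*

$$
-\varepsilon^2\Delta u+W'(u)=\mu,\qquad\partial_nu=0. \tag{7}
$$

*(i) For smooth $\varphi$, with $C$ depending only on $W$,*

$$
\int\varphi^2(\varepsilon^2|\nabla u|^2+u^2)\le C\int\varphi^2(1+\mu^2)+C\varepsilon^2\int|\nabla\varphi|^2u^2,
$$

$$
\int\varphi^2W'(u)^2\le C\int\varphi^2(\mu^2+u^2)+C\varepsilon^4\int|\nabla\varphi|^2|\nabla u|^2.
$$

*The boundary condition is not needed if $\varphi$ has compact support.*

*(ii) The function $w=(u-b_+(\mu))_++(b_-(\mu)-u)_+$ satisfies $\|w\|\le C\varepsilon\|\nabla\mu\|$.*

*(iii) Let $\rho\ge0$ be smooth with $\int_\Omega\rho=1$, and write $\langle f\rangle=\int_\Omega\rho f$. Let $J\subset I$ be compact and suppose $\langle u\rangle\in J$. If $\varepsilon$ is small enough, depending only on $\rho$ and a bound for the energy of $u$, then*

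$$
|\langle\mu\rangle|\le C_J\Big(1+\big\langle|\mu-\langle\mu\rangle|^2\big\rangle^{1/2}\Big),
$$

*where $C_J$ depends only on $J$ and $W$.*

*Proof.* (i) For the first inequality, test (7) with $\varphi^2u$ and use $W'(s)s\ge cs^2-C$.

For the second, let $\beta(s)=W'(s)+Ks$, and let $\beta_\sigma$ be its Yosida approximation. Test $-\varepsilon^2\Delta u+\beta(u)=\mu+Ku$ with $\varphi^2\beta_\sigma(u)$. Use $\beta_\sigma'\ge0$, $\beta\beta_\sigma\ge\beta_\sigma^2$ and Young's inequality. Then let $\sigma\to0$.

(ii) Test with $v=(u-b_+(\mu))_+$. On $\{v>0\}$ we have $W'(u)-\mu\ge\kappa v$. Hence

$$
\kappa\|v\|^2\le-\varepsilon^2\|\nabla v\|^2-\varepsilon^2\int\nabla b_+(\mu)\cdot\nabla v\le\frac{\varepsilon^2}{4\kappa^2}\|\nabla\mu\|^2.
$$

The other part of $w$ is treated in the same way.

(iii) This localizes a standard argument [14]. Put $x=\langle|\mu-\langle\mu\rangle|^2\rangle^{1/2}$. Test with $\rho$ and with $\rho(u-\langle u\rangle)$. The terms containing $\nabla\rho$ are $O(\varepsilon)$ by the energy bound. So, for small $\varepsilon$,

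$$
|\langle\mu\rangle|\le1+\langle|W'(u)|\rangle,\qquad 
\big\langle W'(u)(u-\langle u\rangle)\big\rangle\le1+x\,\langle u^2\rangle^{1/2}.
$$

If $I$ is bounded, then $u$ is bounded and $W'(s)(s-\langle u\rangle)\ge c_J|W'(s)|-C_J$. This proves the claim.

If $I=\mathbb R$, then $Z=\langle|u|^{p+1}\rangle^{1/(p+1)}$ satisfies $Z^{p+1}\le C_J(1+xZ)$. Thus $\langle|W'(u)|\rangle\le C(1+Z^p)\le C_J(1+x)$. ∎

### Energy identities and compactness

We use the chain rule [6, Lemme 3.3] in the Hilbert space $V^*$. It states the following. Let $\mathcal J$ be proper, convex and lower semicontinuous on $V^*$. Suppose that $v\in H^1(0,T;V^*)$, that $\zeta\in L^2(0,T;V)$, and that $\zeta(t)$ is a subgradient of $\mathcal J$ at $v(t)$ for a.e. $t$. Then $\mathcal J(v)$ is absolutely continuous, with derivative $\langle\partial_tv,\zeta\rangle_{V^*,V}$.

Apply this to $\mathcal J(v)=\int\psi\,(\frac{\varepsilon^2}2|\nabla v|^2+W(v)+\frac K2v^2)$, with $\psi$ smooth and positive on $\overline\Omega$. Subtracting the quadratic term gives

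$$
\frac d{dt}\int\psi\,e_\varepsilon=-\int j_\varepsilon\cdot\nabla\big(\psi\mu_\varepsilon-\varepsilon^2\nabla\psi\cdot\nabla u_\varepsilon\big). \tag{8}
$$

By linearity, (8) holds for every smooth $\psi$. The choice $\psi=1$ gives the energy identity $E_\varepsilon'=-\int m(u_\varepsilon)|\nabla\mu_\varepsilon|^2$.

Consequently $u_\varepsilon$ and $\varepsilon\nabla u_\varepsilon$ are bounded in $L^\infty(0,T;L^2)$, and $\nabla\mu_\varepsilon$ is bounded in $L^2(Q)$. By conservation of mass and Lemma 4(iii) with $\rho=1/|\Omega|$,

$$
\|\mu_\varepsilon(t)\|_V\le C(1+\|\nabla\mu_\varepsilon(t)\|). \tag{9}
$$

Lemma 4(i) and elliptic regularity then bound $\varepsilon^2u_\varepsilon$ in $L^2(0,T;H^2)$. Hence (8) bounds $\int\psi e_\varepsilon$ in $W^{1,1}(0,T)$. The theorems of Helly and Arzelà–Ascoli, with a diagonal argument, now give (4). Moreover $u_\varepsilon(t)\rightharpoonup u(t)$ in $L^2$ for every $t$.

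Passing to a further subsequence, we may assume that $\mu_\varepsilon$ converges weakly in $L^2(0,T;V)$, and that

$$
|\nabla\mu_\varepsilon|^2\,dx\,dt\overset*\rightharpoonup\mathcal D
$$

for a finite measure $\mathcal D$ on $\overline Q$.

## 3. The stable phase is isolated

Put $\Lambda=2K+1$. The next lemma is a stationary form of the principle that the stable phase invades every other state [2]. We prove it by the sliding method [5].

**Lemma 5.** *For each $\delta\in(0,1)$ there are $R,a>0$ with the following property. Let $\delta\le\lambda\le1/\delta$, and let $U$ solve*

$$
-\Delta U+W'(U)=\lambda\ \text{ in }\mathbb R^d,\qquad -1\le U\le b(\lambda).
$$

*If $\lambda\ge\Lambda$, or if the mean of $\min\{1,|U-b(\lambda)|\}$ over $B_R$ is at most $a$, then $U\equiv b(\lambda)$.*

*Proof.* Since $U$ and $\Delta U$ are bounded, $U\in C^1$ and $|\nabla U|\le C_\delta$.

Let $q:[0,h]\to[-1,1]$ be the strictly decreasing solution of

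$$
q'=-\sqrt{2W(q)+\delta(1-q)},\qquad q(0)=1,\quad q(h)=-1.
$$

The length $h$ is finite. Moreover $q'(0)=0$ and $q''=W'(q)-\delta/2$.

Choose $\vartheta>0$ so small that $-1-\vartheta\in I$, $K\vartheta<\delta$, and $|W'(s-\vartheta)-W'(s)|\le\delta/8$ on $[-1,1]$. Choose $R_0\geq1$ with $(d-1)\max|q'|/R_0\le\delta/4$. Put $R=R_0+h$ and

$$
\psi(x)=q\big((|x|-R_0)_+\big)-\vartheta\qquad(|x|\le R).
$$

Then $\psi\in C^{1,1}$, $\psi\le1-\vartheta$, and $\psi<-1$ on $\partial B_R$. Also

$$
\Delta\psi\ge W'(\psi)-\tfrac78\delta\quad\text{a.e.}
$$

No translate $\tilde\psi$ of $\psi$ can touch $U$ from below. Indeed, a contact point would be interior, and near it

$$
\Delta(U-\tilde\psi)\le W'(U)-W'(\tilde\psi)-\delta/8<0.
$$

This is impossible at a minimum.

Suppose the mean condition holds. If $a$ is small, the gradient bound gives $U>1-\vartheta\ge\psi$ on $\overline B_R$. The set of $y$ such that $U>\psi(\cdot-y)$ on $\overline B_R(y)$ is therefore nonempty. It is open, and it is closed because contact is impossible. Hence $U>1-\vartheta$ everywhere.

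Under either hypothesis, the bound $W'(s)\le K(1-s)$ for $s\le1$ now shows that $W'<\lambda$ on $[\inf U,b(\lambda))$. Suppose $\inf U<b(\lambda)$. Then $\Delta U\le-c$ on $\{U<\inf U+c\}$ for some $c>0$. For small $\sigma>0$, the function $U+\sigma|x|^2$ attains its minimum in this open set, where it is strictly superharmonic. This is a contradiction. ∎

The symmetric statement holds for negative $\lambda$.

## 4. The limit at a fixed time

**Proposition 6.** *Let $(u_\varepsilon,\mu_\varepsilon)$ solve (7), with bounded energy. Suppose that $u_\varepsilon\rightharpoonup u$ in $L^2$, $\mu_\varepsilon\rightharpoonup\mu$ in $V$, and $e_\varepsilon\overset*\rightharpoonup e$ on $\overline\Omega$. Then $u\in I$ a.e. and $e$ is absolutely continuous. Put*

$$
P=\{|u|>1,\ e=F(u)\},\qquad g=F'(u)\mathbf 1_P,\qquad X_k=e-\ell_k(u).
$$

*(a) We have $g\in V$ and $\nabla g=\mathbf 1_P\nabla\mu$. Moreover $\mu=g$ on $P\cup\{e=0\}$, and $u_\varepsilon\to u$ in measure on $P$.*

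*(b) We have $b(-\Lambda)\le u\le b(\Lambda)$ a.e. outside $P$.*

*(c) At a.e. point, for all $k$ with $\delta\le|k|\le1/\delta$,*

$$
X_k\le C_\delta|g-k|^2,\qquad\text{and}\qquad X_k\ge c_\delta>0\ \text{ if }|g|\le\delta/2.
$$

*The constants depend only on $\delta$, $W$ and $d$.*

*Proof.* We may pass to subsequences freely.

**Step 1: the Young measure.** Let $(\nu_x)$ be the Young measure of $u_\varepsilon$, and let $w_\varepsilon$ be as in Lemma 4(ii). We have $\mu_\varepsilon\to\mu$ and $w_\varepsilon\to0$ in $L^2$. Hence $u_\varepsilon^2$ is equi-integrable, and $\nu_x$ is supported in $[b_-(\mu(x)),b_+(\mu(x))]$.

By Lemma 4(i), $W'(u_\varepsilon)$ is bounded in $L^2$. Since $\varepsilon^2\Delta u_\varepsilon\to0$ in distributions,

$$
\mu(x)=\int W'\,d\nu_x. \tag{10}
$$

Let $S$ be the set of $x$ such that $\mu(x)\ne0$ and $\nu_x$ is the point mass at $b(\mu(x))$. We shall show that $S=P$.

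Put $f_\varepsilon=\min\{1,|u_\varepsilon-b_+(\mu_\varepsilon)|\}$. Its weak-$*$ limit is

$$
f(x)=\int\min\{1,|s-b_+(\mu(x))|\}\,d\nu_x(s).
$$

Thus $S\cap\{\mu>0\}=\{\mu>0,\ f=0\}$.

**Step 2: a gap.** Fix $\delta\in(0,1)$, the constants $R,a$ of Lemma 5, and a ball $B\Subset\Omega$. Let $\tilde f_\varepsilon(x)$ and $\tilde\mu_\varepsilon(x)$ be the means of $f_\varepsilon$ and $\mu_\varepsilon$ over $B_{R\varepsilon}(x)$. For $L\ge R$ and $L\varepsilon<\operatorname{dist}(B,\partial\Omega)$, let

$$
Z_\varepsilon^L=\Big\{x\in B:\ \int_{B_{L\varepsilon}(x)}\big(\varepsilon^2|\nabla\mu_\varepsilon|^2+w_\varepsilon^2\big)>\varepsilon^d/L\Big\}.
$$

Fubini's theorem and Lemma 4(ii) give

$$
|Z_\varepsilon^L|\le CL^{d+1}\varepsilon^2. \tag{11}
$$

We claim that for every $\gamma\in(0,a/2)$ there is $L$ such that, whenever $x\in B\setminus Z_\varepsilon^L$ and $\delta\le\tilde\mu_\varepsilon(x)\le1/\delta$,

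$$
\text{either}\quad\tilde f_\varepsilon(x)<\gamma,\qquad\text{or}\quad\tilde f_\varepsilon(x)>a\ \text{ and }\ \tilde\mu_\varepsilon(x)<\Lambda. \tag{12}
$$

Otherwise there are counterexamples $(x_n,\varepsilon_n)$ with $L=n\to\infty$. Let $U_n$, $\hat\mu_n$, $\hat w_n$ be the functions $u_{\varepsilon_n}$, $\mu_{\varepsilon_n}$, $w_{\varepsilon_n}$ in the variable $y=(x-x_n)/\varepsilon_n$. Then

$$
\int_{B_n}\big(|\nabla\hat\mu_n|^2+\hat w_n^2\big)\le1/n.
$$

Along a subsequence, $\hat\mu_n$ converges in $H^1_{\rm loc}$ to a constant $\lambda\in[\delta,1/\delta]$. Since $|U_n|\le1+|\hat\mu_n|/\kappa+\hat w_n$, the sequence $U_n$ is bounded in $L^2_{\rm loc}$. Lemma 4(i) with $\varepsilon=1$ bounds $\nabla U_n$ and $W'(U_n)$ in $L^2_{\rm loc}$.

A subsequence therefore converges in $L^2_{\rm loc}$ to an entire solution $U$ with $-1\le U\le b(\lambda)$. The mean of $\min\{1,|U-b(\lambda)|\}$ over $B_R$ is at least $\gamma$. In addition, either this mean is at most $a$, or $\lambda\ge\Lambda$. This contradicts Lemma 5 and proves (12).

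**Step 3: Sobolev regularity.** Let $\zeta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,a/2]$ and to $0$ on $[a,\infty)$. Put $\chi_\varepsilon=\zeta(\tilde f_\varepsilon)$. Since $0\le f_\varepsilon\le1$, we have $|\nabla\chi_\varepsilon|\le C/\varepsilon$.

Let $\Theta\in C^1(\mathbb R)$ vanish outside $(\delta,1/\delta)$. By (12), the function $\Theta(\tilde\mu_\varepsilon)\nabla\chi_\varepsilon$ vanishes outside $Z^L_\varepsilon$ for a fixed $L$. So (11) gives

$$
\nabla\big(\Theta(\tilde\mu_\varepsilon)\chi_\varepsilon\big)=\Theta'(\tilde\mu_\varepsilon)\chi_\varepsilon\nabla\tilde\mu_\varepsilon+O(\varepsilon)\quad\text{in }L^1(B). \tag{13}
$$

We have $\tilde\mu_\varepsilon\rightharpoonup\mu$ in $H^1(B)$. Hence $\Theta(\tilde\mu_\varepsilon)\chi_\varepsilon$ is bounded in $W^{1,1}(B)$, and so is precompact in $L^1(B)$. Taking $\Theta>0$ on $(\delta,1/\delta)$, we find a subsequence along which $\chi_\varepsilon$ converges a.e. on $B\cap\{\delta<\mu<1/\delta\}$. Call the limit $\chi$.

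Now use (11), (12) for arbitrary $\gamma$, and $\tilde f_\varepsilon\overset*\rightharpoonup f$. At a.e. point of this set, either $\chi=1$ and $f=0$, or else $\chi=0$, $f\ge a$ and $\mu\le\Lambda$. Thus $\chi=\mathbf 1_S$ there. Since $B$ is arbitrary,

$$
f\ge a\quad\text{and}\quad\mu\le\Lambda\qquad\text{a.e. on }\{\delta<\mu<1/\delta\}\setminus S. \tag{14}
$$

Passing to the limit in (13) gives

$$
\nabla\big(\Theta(\mu)\mathbf 1_S\big)=\Theta'(\mu)\mathbf 1_S\nabla\mu\quad\text{in }\Omega.
$$

Since $\delta$ is arbitrary, this holds for all $\Theta\in C_c^1(0,\infty)$. Choose such functions with $|\Theta_n'|\le2$, and with $\Theta_n(\lambda)\to\lambda$ and $\Theta_n'(\lambda)\to1$ for $\lambda>0$. Arguing symmetrically on $\{\mu<0\}$, we obtain

$$
g_S:=\mu\mathbf 1_S\in V,\qquad\nabla g_S=\mathbf 1_S\nabla\mu.
$$

Outside $S$ we also have $|\mu|\le\Lambda$, and hence $\operatorname{supp}\nu_x\subset[b(-\Lambda),b(\Lambda)]$.

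**Step 4: the energy.** Let $\delta\le k\le1/\delta$; negative $k$ is symmetric. Put $z=b(k)$ and $V_k(x)=\int|s-z|^2d\nu_x$. By (W1),

$$
W(s)-\ell_k(s)\le(W'(s)-k)(s-z)+\tfrac K2(s-z)^2.
$$

Testing (7) with $\varphi(u_\varepsilon-z)$, where $0\le\varphi\in C^1(\overline\Omega)$, therefore gives

$$
\int\varphi\big(e_\varepsilon-\ell_k(u_\varepsilon)\big)\le\int\varphi\Big[(\mu_\varepsilon-k)(u_\varepsilon-z)+\tfrac K2(u_\varepsilon-z)^2\Big]+O(\varepsilon).
$$

Together with (6), this yields

$$
c_\delta V_k\le X_k\le|\mu-k|^2+(K+1)V_k \tag{15}
$$

as measures on $\overline\Omega$. In particular $e$ is absolutely continuous. By continuity in $k$, (15) holds for all $k$ outside one null set.

On $S$ we have $\mu=g_S$ and $V_k=|b(g_S)-b(k)|^2\le C_\delta|g_S-k|^2$. Outside $S$, the right side of (15) is at most $C_\delta$, while $|g_S-k|\ge\delta$. Hence $X_k\le C_\delta|g_S-k|^2$ a.e.

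Next suppose $|g_S(x)|\le\delta/2$. There are two cases.

- If $\mu(x)\le\delta/2$, then $V_k\ge(b(\delta)-b(\delta/2))^2$.
- If $\mu(x)>\delta/2$, then $x\notin S$ and $\mu(x)\le\Lambda$. By (14), used with a smaller $\delta$, we have $f(x)\ge a'$ for some $a'=a'(\delta)>0$. On the other hand, (10) gives
$$
f(x)\le V_k^{1/2}+\kappa^{-1}|\mu(x)-k|\le V_k^{1/2}+\kappa^{-1}\int|W'(s)-W'(z)|\,d\nu_x(s).
$$
Since $W'$ is uniformly continuous on compact subsets of $I$, this forces $V_k\ge c_\delta$.

In both cases $X_k\ge c_\delta$.

Finally, if $|u(x)|>1$, the choice $k=F'(u(x))$ gives $X_k(x)=e(x)-F(u(x))$. By the two bounds just proved, this vanishes if $x\in S$ and is positive otherwise. Thus $S=P$ and $g_S=g$ a.e.

On $\{e=0\}$ the measure $\nu_x$ is supported in $\{W=0\}$, so $\mu=0$ there by (10). All the assertions follow. ∎

### Proof of Theorem 2(1)

Call $t$ *good* if (7) holds at time $t$ for every $\varepsilon$ in the sequence, and $\liminf\|\mu_\varepsilon(t)\|_V<\infty$. Almost every $t$ is good.

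At a good time, Proposition 6 applies along a subsequence depending on $t$. However, $P(t)$ and $g(t)$ are determined by $u(t)$ and $e(t)$. They therefore do not depend on that subsequence, and they are jointly measurable in $(x,t)$. Since $\|g(t)\|_V\le\liminf\|\mu_\varepsilon(t)\|_V$, Fatou's lemma gives $g\in L^2(0,T;V)$.

Fix $n$. For a.e. $t$, Proposition 6(a) and a subsequence argument show that

$$
\mathbf 1_{\{\|\mu_\varepsilon(t)\|_V\le n\}}\Big(\int_{P(t)}\min\{1,|u_\varepsilon-u|\}+\int_{P(t)\cup\{e(t)=0\}}\min\{1,|\mu_\varepsilon-g|\}\Big)\to0.
$$

The times with $\|\mu_\varepsilon(t)\|_V>n$ have measure at most $C/n^2$. By dominated convergence,

$$
u_\varepsilon\to u\ \text{ in measure on }P,\qquad\mu_\varepsilon\to g\ \text{ in measure on }P\cup\{e=0\}. \tag{16}
$$

The weak limit of $\mu_\varepsilon$ thus equals $g$ on $P$, so their spatial gradients agree a.e. on $P$. Since $m$ is bounded and continuous, $j=m(u)\nabla g$ on $P$. ∎

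## 5. The stable phase is not lost abruptly

For every $t$, let $X_k(t)=e(t)-\ell_k(u(t))\,dx$. By (6), this is a nonnegative measure on $\overline\Omega$, and

$$
X_k(t)\ge c_\delta|u(t)-b(k)|^2dx\qquad(|k|\ge\delta). \tag{17}
$$

In the next lemma it is essential that $N$ may be arbitrarily large. This lets us handle possible concentrations of the dissipation measure $\mathcal D$.

**Lemma 7.** *Given $\delta\in(0,1)$, $N\ge1$ and $\gamma>0$, there are $\theta,\alpha,\eta_0>0$ with the following property. Let $\eta\le\eta_0$, $\tau=\theta\eta^2$, $x\in\Omega$, $0\le t\le T-\tau$ and $\delta\le|k|\le1/\delta$. If*

$$
X_k(t)\big(\overline B_{2\eta}(x)\big)\le\alpha\eta^d\qquad\text{and}\qquad\mathcal D\big(\overline B_{2\eta}(x)\times[t,t+\tau]\big)\le N\eta^d, \tag{18}
$$

*then $X_k(t+\tau)(B_{\eta/2}(x))\le\gamma\eta^d$.*

*Proof.* Let $L\ge1$ be a parameter and put $r=\eta/L$. Constants $C$ below do not depend on $N,L,\theta,\alpha,\eta$.

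For small $r$ and $y\in\Omega$, the set $\Omega\cap B_r(y)$ is star-shaped with respect to a ball of radius $cr$. It therefore has measure comparable to $r^d$ and Poincaré constant at most $Cr$. This fixes $\eta_0$.

**Step 1: a local bound for $\mu_\varepsilon$.** Cover $\Omega\cap B_\eta(x)$ by sets $D_i=\Omega\cap B_r(y_i)$ of bounded overlap, with $y_i\in\Omega\cap B_\eta(x)$. Choose $\rho_i\in C_c^\infty(B_r(y_i))$ with

$$
\int_\Omega\rho_i=1,\qquad0\le\rho_i\le Cr^{-d},\qquad|\nabla\rho_i|\le Cr^{-d-1}.
$$

By (17) and (18), we have $|\int\rho_iu(t)-b(k)|\le C(L^d\alpha)^{1/2}$. For $s\in[t,t+\tau]$, the first equation of (1) and (18) give

$$
\Big|\int\rho_i\big(u_\varepsilon(s)-u_\varepsilon(t)\big)\Big|\le m_1\int_t^{t+\tau}\!\!\int|\nabla\rho_i||\nabla\mu_\varepsilon|\le CL^{1+d/2}(\theta N)^{1/2}+o(1)
$$

as $\varepsilon\to0$. Take $\alpha$ and $\theta$ small in terms of $\delta,L,N$. Then, for small $\varepsilon$,

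$$
\int\rho_iu_\varepsilon(s)\in J:=[b(-2/\delta),b(2/\delta)]\qquad\text{for all }i\text{ and all }s\in[t,t+\tau].
$$

Lemma 4(iii) and Poincaré's inequality now give, for a.e. such $s$,

$$
\int_{D_i}\mu_\varepsilon^2\le Cr^d+Cr^2\int_{D_i}|\nabla\mu_\varepsilon|^2.
$$

Summing over $i$ and integrating in time, we get

$$
\limsup_{\varepsilon\to0}\int_t^{t+\tau}\!\!\int_{\Omega\cap B_\eta(x)}(1+\mu_\varepsilon^2)\le C\Big(\theta+\frac N{L^2}\Big)\eta^{d+2}. \tag{19}
$$

**Step 2: the local energy.** Take $\varphi\in C_c^\infty(B_\eta(x))$ with $0\le\varphi\le1$, $\varphi=1$ on $B_{\eta/2}(x)$, and $|\nabla\varphi|\le4/\eta$.

Apply the $H^2$ estimate for the Neumann problem in $\Omega$ to $\varphi u_\varepsilon$, whose normal derivative is $u_\varepsilon\partial_n\varphi$. It gives

$$
\|\varphi D^2u_\varepsilon\|\le C\|\varphi\Delta u_\varepsilon\|+C_\varphi\|u_\varepsilon\|_V,
$$

with $C$ independent of $\varphi$. By (7), Lemma 4(i) and the energy bound,

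$$
\varepsilon^2\|\varphi D^2u_\varepsilon\|\le C\|\varphi(1+|\mu_\varepsilon|)\|+C_\varphi\varepsilon.
$$

Use (8) with $\psi=\varphi^2$, and discard the nonpositive dissipation term:

$$
\begin{aligned}
\frac d{dt}\int\varphi^2\big(e_\varepsilon-\ell_k(u_\varepsilon)\big)
&=-\int j_\varepsilon\cdot\nabla\big(\varphi^2(\mu_\varepsilon-k)-\varepsilon^2\nabla(\varphi^2)\cdot\nabla u_\varepsilon\big)\\
&\le\frac C\eta\|\nabla\mu_\varepsilon\|_{L^2(\Omega\cap B_\eta(x))}\|\varphi(1+|\mu_\varepsilon|)\|+C_\varphi\varepsilon\|\nabla\mu_\varepsilon\|.
\end{aligned}
$$

Integrate over $[t,t+\tau]$ and let $\varepsilon\to0$. By (18) and (19),

$$
X_k(t+\tau)\big(B_{\eta/2}(x)\big)\le\Big[\alpha+CN^{1/2}\big(\theta+N/L^2\big)^{1/2}\Big]\eta^d.
$$

Choose first $L$ large, and then $\theta$ and $\alpha$ small. ∎

**Lemma 8.** *For $\delta\in(0,1)$, let*

$$
A_\tau^\delta=\{(x,t)\in\Omega\times(0,T-\tau):\ \delta\le|g(x,t)|\le1/\delta,\ \ g(x,t+\tau)=0\}.
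$$

*Then $|A_\tau^\delta|=o(\tau)$ as $\tau\to0$.*

*Proof.* Extend $g$ to an element of $L^2(0,T;H^1(\mathbb R^d))$, and put

$$
\omega_\eta(x,t)=\eta^{-d}\int_{B_{2\eta}}|g(x+y,t)-g(x,t)|^2dy.
$$

The function $\eta^{-2}\omega_\eta$ is bounded by a constant times an average of spatial translates of $|\nabla g|^2$. This family is therefore equi-integrable on $Q$. Fix $\alpha'>0$. The measure of $\{\omega_\eta>\alpha'\}$ tends to zero, and hence

$$
|\{\omega_\eta>\alpha'\}|\le\frac{\eta^2}{\alpha'}\int_{\{\omega_\eta>\alpha'\}}\eta^{-2}\omega_\eta=o(\eta^2). \tag{20}
$$

Fix $\gamma>0$ such that $\gamma\eta^d<\frac12c_\delta|\Omega\cap B_{\eta/2}(x)|$ for all $x\in\Omega$ and all small $\eta$. Here $c_\delta$ is the constant of Proposition 6(c). Given $N$, take $\theta,\alpha$ from Lemma 7, and put $\eta=(\tau/\theta)^{1/2}$.

Let $(x,t)\in A_\tau^\delta$, with $t$ and $t+\tau$ good. We claim that, if $\alpha'$ is small, at least one of the following fails:

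$$
\omega_\eta(x,t)\le\alpha',\qquad\omega_\eta(x,t+\tau)\le\alpha',\qquad\mathcal D\big(\overline B_{2\eta}(x)\times[t,t+\tau]\big)\le N\eta^d.
$$

Suppose all three hold, and put $k=g(x,t)$. The upper bound in Proposition 6(c) gives (18), provided $C_\delta\alpha'\le\alpha$. Hence $X_k(t+\tau)(B_{\eta/2}(x))\le\gamma\eta^d$.

On the other hand, $g(x,t+\tau)=0$. For small $\alpha'$, the second condition therefore implies $|g(\cdot,t+\tau)|\le\delta/2$ on at least half of $\Omega\cap B_{\eta/2}(x)$. On that half, $X_k(t+\tau)\ge c_\delta$. This contradicts the choice of $\gamma$ and proves the claim.

By (20), the first two conditions fail on sets of measure $o(\tau)$. By Fubini's theorem, the third fails on a set of measure at most $C\tau\mathcal D(\overline Q)/N$. Thus $\limsup_{\tau\to0}|A_\tau^\delta|/\tau\le C/N$, and $N$ is arbitrary. ∎

## 6. Proofs of the theorems

Put $\Phi=F(u)\mathbf 1_P$ and $J_\Lambda=[b(-\Lambda),b(\Lambda)]$. There are constants $C_0$ and $M>0$ such that every affine function $\ell\le F$ satisfies

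$$
\ell\le C_0\ \text{ on }J_\Lambda,\qquad\text{and}\qquad\ell\le0\ \text{ on }J_\Lambda\ \text{ if }|\ell'|\ge M. \tag{21}
$$

The first bound is clear. For the second, if $\ell'>0$ and $s\in J_\Lambda$, then

$$
\ell(s)\le F(b(\Lambda+1))-\ell'\,\big(b(\Lambda+1)-b(\Lambda)\big).
$$

The case $\ell'<0$ is symmetric.

### Theorem 2(2) for positive times

Let $0<\delta\le1/(M+1)$. Define

$$
G_\delta(\lambda)=\operatorname{sign}(\lambda)(|\lambda|-\delta)_+,\qquad F_\delta(s)=\int_0^sG_\delta(F'(\sigma))\,d\sigma,\qquad\Phi_\delta=F_\delta(u)\mathbf 1_P.
$$

The function $F_\delta$ is convex and nonnegative, and it increases to $F$ as $\delta\downarrow0$. We claim that, a.e. in $\Omega\times(0,T-\tau)$,

$$
\Phi_\delta(r+\tau)-\Phi_\delta(r)\ge G_\delta(g(r))\big(u(r+\tau)-u(r)\big)-C_0\mathbf 1_{A_\tau^\delta}. \tag{22}
$$

If $|g(r)|\le\delta$, then $\Phi_\delta(r)=G_\delta(g(r))=0$, and (22) is clear.

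Otherwise, let $\ell\le F_\delta\le F$ be the tangent to $F_\delta$ at $u(r)$. Its slope is $G_\delta(g(r))$, and (22) reads

$$
\Phi_\delta(r+\tau)\ge\ell(u(r+\tau))-C_0\mathbf 1_{A_\tau^\delta}.
$$

If $g(r+\tau)\ne0$, this follows from $\ell\le F_\delta$. If $g(r+\tau)=0$, then $u(r+\tau)\in J_\Lambda$ by Proposition 6(b). Use the first part of (21) when $|g(r)|\le1/\delta$, and the second part when $|g(r)|>1/\delta$. This proves (22).

Integrate (22) over $\Omega\times(s,t)$ and divide by $\tau$. Since $\partial_tu=\operatorname{div}j$ in $V^*$, the right side becomes

$$
-\int_s^t\!\!\int_\Omega\nabla G_\delta(g(r))\cdot\Big(\frac1\tau\int_r^{r+\tau}j\Big)\,dx\,dr+O\big(|A_\tau^\delta|/\tau\big).
$$

Let $\tau\to0$, using Lemma 8, with $s,t$ Lebesgue points of $\int_\Omega\Phi_\delta$. Then let $\delta\to0$ along a sequence. For all $s<t$ in a set $\mathcal T$ of good times of full measure, we obtain

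$$
\int_\Omega\Phi(t)-\int_\Omega\Phi(s)\ge-\int_s^t\!\!\int_\Omega j\cdot\nabla g=-\int_s^t\!\!\int_{P(r)}\frac{|j|^2}{m(u)}. \tag{23}
$$

The equality uses part 1 of the theorem and $\nabla g=0$ a.e. outside $P$.

The energy identity, (16) and weak lower semicontinuity give

$$
e(t)(\overline\Omega)-e(s)(\overline\Omega)=-\lim_{\varepsilon\to0}\int_s^t\!\!\int_\Omega\frac{|j_\varepsilon|^2}{m(u_\varepsilon)}\le-\int_s^t\!\!\int_{P(r)}\frac{|j|^2}{m(u)}-\frac1{m_1}\int_s^t\!\!\int_{\Omega\setminus P(r)}|j|^2.
$$

Subtracting (23) proves (5) for $s,t\in\mathcal T$.

### Theorem 2(2) at the initial time

Take $\tau_n\to0$ in $\mathcal T$ such that $\Phi(\tau_n)\,dx$ converges weakly-$*$ to a measure $\Phi_*$ on $\overline\Omega$. We show that

$$
\Phi_*\ge F(u_0)\mathbf 1_{P(0)}\,dx. \tag{24}
$$

Since the total energy is nonincreasing, (24) gives $\limsup Y(\tau_n)\le Y(0)$. This proves (5) for $s=0$.

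*Large values of $u_0$.* For $|k|\ge M$, (21) gives $\Phi(\tau_n)\ge\ell_k(u(\tau_n))$ a.e. Hence $\Phi_*\ge\ell_k(u_0)\,dx$. Taking the supremum over rational $k$ proves (24) on the set where $u_0\notin(b(-M),b(M))$. This includes the set where $u_0$ is an endpoint of $I$.

*The remaining values.* Fix $\delta$, and let

$$
P^\delta=\{x\in P(0):\ u_0(x)\in I,\ \delta\le|F'(u_0(x))|\le1/\delta\}.
$$

At good times, for $\delta\le|k|\le1/\delta$,

$$
\Phi\ge F(b(k))-C_\delta X_k^{1/2}. \tag{25}
$$

On $P$ this follows from convexity and (17). Outside $P$ it follows from $X_k\ge c_\delta$.

Fix $N$ and $\gamma$, take $\theta,\alpha$ from Lemma 7, and put $\eta_n=(\tau_n/\theta)^{1/2}$. For a.e. $x\in P^\delta$, with $k=F'(u_0(x))$, differentiation of measures gives

$$
\eta_n^{-d}X_k(0)\big(\overline B_{2\eta_n}(x)\big)\to0.
$$

By Fubini's theorem, the second condition in (18), with $t=0$, fails on a set of $x$ of measure at most $C/N$. Lemma 7 and (25) therefore show that $B_{\eta_n/2}(x)\subset\Omega$ and

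$$
\frac1{|B_{\eta_n/2}|}\int_{B_{\eta_n/2}(x)}\Phi(\tau_n)\ge F(u_0(x))-C_\delta\gamma^{1/2}
$$

for all $x\in P^\delta$ outside a set of measure $C/N+o(1)$.

Multiply by a nonnegative continuous function and integrate over these $x$. Let $n\to\infty$, and then let $N\to\infty$ and $\gamma\to0$. Since $F(u_0)$ is bounded on $P^\delta$, we get $\Phi_*\ge F(u_0)\mathbf 1_{P^\delta}\,dx$. As $\delta$ is arbitrary, (24) follows. ∎

### Theorem 2(3)

Write $j=\nabla\mathcal A(g)+j_0$, where $j_0=j\mathbf 1_{Q\setminus P}$. Then

$$
\frac12\frac d{dt}\|u-\bar u\|_*^2=\int\big(\mathcal A(F'(\bar u))-\mathcal A(g)\big)(u-\bar u)-\int j_0\cdot\nabla\mathcal N(u-\bar u).
$$

On $P(t)$ we have $g=F'(u)$, so the first integrand is nonpositive by monotonicity. Outside $P(t)$ we have $g=0$. By convexity, the integrand there is at most

$$
m_1\big[F'(\bar u)(u-\bar u)\big]_+\le m_1F(u)\le m_1e.
$$

The first integral is thus at most $m_1Y(t)\le m_1Y(0)$. By (5), also $\int_0^T\|j_0\|^2\le m_1Y(0)$. Hence $Z=\sup_{[0,t]}\|u-\bar u\|_*$ satisfies

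$$
Z^2\le2m_1tY(0)+2Z\sqrt{m_1tY(0)}.
$$

It follows that $Z^2\le(1+\sqrt3)^2m_1tY(0)\le8m_1tY(0)$. ∎

### Theorem 1

Take any subsequence satisfying (4). The measures $e(0)\ge F(u_0)\,dx$ have the same mass. They are therefore equal, and $Y(0)=0$.

Theorem 2 gives $u=\bar u$ and $Y(t)=0$ for a.e. $t$. Thus $e=0$ a.e. outside $P$. Consequently $e=F(\bar u)$ and $g=F'(\bar u)$ a.e. in $Q$.

By the chain rule, $\int F(\bar u(t))$ is continuous in $t$, and

$$
\int_\Omega F(\bar u(t))+\int_0^t\!\!\int_\Omega m(\bar u)|\nabla g|^2=\int_\Omega F(u_0).
$$

The function $e(t)(\overline\Omega)$ is nonincreasing and is at least $\int F(\bar u(t))$. The two agree at $t=0$ and for a.e. $t$. They therefore agree for every $t$, which proves the convergence of the energies.

The energy identities now give

$$
\int_Qm(u_\varepsilon)|\nabla\mu_\varepsilon|^2\to\int_Pm(\bar u)|\nabla g|^2.
$$

By (16), $\sqrt{m(u_\varepsilon)}\nabla\mu_\varepsilon\rightharpoonup\sqrt{m(\bar u)}\nabla g$ in $L^2(P)$. This convergence must then be strong, and $\nabla\mu_\varepsilon\to0$ in $L^2(Q\setminus P)$. Hence $\nabla\mu_\varepsilon\to\nabla g$ in $L^2(Q)$.

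By (16) again, $\mu_\varepsilon\to g$ in measure on $Q$. With Poincaré's inequality, this shows that the spatial means converge in measure on $(0,T)$. By (9), their squares are equi-integrable. So $\mu_\varepsilon\to g$ in $L^2(0,T;V)$.

The limit does not depend on the subsequence, so the whole family converges. ∎

## 7. Failure of the slope inequality

We prove Proposition 3. The plan is to build a radial solution of $-\Delta U+W'(U)=\lambda$ which is constant outside a ball and has large mean. It is a critical nucleus in the sense of Cahn and Hilliard [7]. We prescribe $U$ and read off $W$.

Let $R$ be large and put $\lambda=R^{-5/3}$. For $s\ge1$, set $W(s)=(s-1)^2/(2R^2)$. Let $\Psi$ be the radial solution of $\Delta\Psi=\Psi$ with $\Psi(0)=1$. For $r=|x|\le R$, put

$$
U(r)=1+\lambda R^2\Big(1-\frac{\Psi(r/R)}{\Psi(1)}\Big).
$$

This solves the equation in $B_R$. Its mean over $B_R$ is at least $cR^{1/3}$, and $\sigma:=-U'(R)$ is a positive constant times $R^{-2/3}$.

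Fix smooth functions $h$ and $\zeta$ on $[0,1]$ such that:

- $h>0$ on $(0,1)$, $\int_0^1h=1$, and $0\le\zeta\le1$;
- $h(y)=y^2$ and $\zeta=1$ on $[0,\frac14]$;
- $h(y)=(1-y)^3$ and $\zeta=0$ near $y=1$.

Let $v$ solve $(r^{d-1}v)'=\lambda r^{d-1}$ with $v(R)=\sigma$. Continue $U$ to $[R,R+1]$ by

$$
-U'(r)=(R/r)^{d-1}h(r-R)+\zeta(r-R)\,v(r).
$$

Then $U$ is strictly decreasing on this interval, and $s_*:=U(R+1)\to0$ as $R\to\infty$. Put $U=s_*$ for $r\ge R+1$.

Define $W$ on $[s_*,1]$ by $W(1)=0$ and $W'(U(r))=\Delta U(r)+\lambda$. Near both ends of $[R,R+1]$ we can compute explicitly:

$$
W'(U(r))=\begin{cases}-2(R/r)^{d-1}(r-R),&R\le r\le R+\frac14,\\[2pt] \lambda+3(R/r)^{d-1}(R+1-r)^2,&r\text{ near }R+1.\end{cases}
$$

Thus $W'$ is continuous, $W'(1)=0$ and $W'(s_*)=\lambda$. Also $W''$ is locally bounded on $(s_*,1]$ and positive near $s_*$. Hence $W''$ is bounded below.

We check that $W>0$ on $[s_*,1)$. For $R<r\le R+\frac14$, this follows from $W'(U(r))<0$. For $R+\frac14\le r\le R+1$, multiply the equation by $U'$ and integrate:

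$$
W(U(r))=\frac{U'(r)^2-\sigma^2}2+(d-1)\int_R^r\frac{U'(\rho)^2}\rho\,d\rho-\lambda(1-U(r))\ge\frac cR-CR^{-4/3}>0.
$$

This is where $d\ge2$ is used.

Extend $W$ to $[-1,s_*]$ as a smooth nonnegative function which matches the value and slope at $s_*$ and has $W(-1)=W'(-1)=0$. For $s\le-1$, put $W(s)=(s+1)^2/2$. Then (W1)–(W3) hold, and $U$ is an entire solution. Fix $R$ so large that the mean $s^*$ of $U$ over the cube $[-R-1,R+1]^d$ exceeds $1$.

Take a cube $\Omega'\Subset\Omega$ and a cubic grid of mesh $2(R+1)\varepsilon$. In each cell contained in $\Omega'$, with centre $x_i$, put $u_\varepsilon(x)=U((x-x_i)/\varepsilon)$. Put $u_\varepsilon=s_*$ elsewhere.

These functions solve (7) with $\mu_\varepsilon\equiv\lambda$, and their energies are bounded. Their weak limit $u$ equals $s^*>1$ on $\Omega'$ and $s_*\in(-1,1)$ elsewhere. Therefore

$$
F'(u)=F'(s^*)\mathbf 1_{\Omega'}\notin H^1(\Omega).\qquad∎
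$$
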